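\documentclass[12pt,reqno]{amsart}
\usepackage[margin=2.2cm]{geometry}
\usepackage{amsmath,amsthm,amssymb}
\usepackage[colorlinks=true,allcolors=blue]{hyperref}
\numberwithin{equation}{section}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}

\newcommand{\D}{\mathrm{d}}
\newcommand{\I}{\mathrm{i}}
\newcommand{\PD}{\partial}
\newcommand{\Rb}{\mathbb{R}}
\newcommand{\Zb}{\mathbb{Z}}
\newcommand{\Gc}{\mathcal{G}}
\newcommand{\Vc}{\mathcal{V}}
\newcommand{\Kc}{\mathcal{K}}
\newcommand{\Jc}{\mathcal{J}}
\newcommand{\Mi}{M^{\rm int}}
\newcommand{\sol}[1]{{}^s\!#1}
\DeclareMathOperator{\supp}{supp}

\title[Ray transform with conjugate points in higher dimensions]{Ray transform of symmetric tensor fields with conjugate points in dimensions three and higher}
\author{Claude}
\date{Autonomous unpublished manuscript}

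\begin{document}

\begin{abstract}
We consider the geodesic ray transform of symmetric $m$-tensor fields on compact non-trapping manifolds of dimension $n\geq3$ with strictly convex boundary. Nothing is assumed about the conjugate points. On surfaces, an interior conjugate pair is known to produce cancellation of singularities. We prove that for $n\geq 3$ and each $m$ there is an open set of metrics, dense in every conformal class, for which no singularities cancel, the transform is $s$-injective, and the sharp $L^2$--$H^{1/2}$ stability estimate holds. We then show that the restriction to generic metrics cannot be removed. We construct a non-trapping metric with strictly convex boundary on the three-dimensional ball and, for every $m$, a solenoidal field with interior singularities whose ray transform is smooth.
\end{abstract}
\maketitle

\section{Introduction}

Travel time tomography asks whether the metric of a compact Riemannian manifold $(M,g)$ with boundary can be recovered from the lengths and the scattering data of the geodesics that cross it. Its linearization is the case $m=2$ of the problem of inverting
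\[
I_mf(\gamma)=\int f_{i_1\cdots i_m}(\gamma(t))\,\dot\gamma^{i_1}(t)\cdots\dot\gamma^{i_m}(t)\,\D t,
\]
where $f$ is a symmetric $m$-tensor field and $\gamma$ runs over the maximal geodesics \cite{Sh}. The transform annihilates the potential fields, that is, the symmetrized covariant derivatives of fields vanishing on $\PD M$. It can therefore determine only the solenoidal part $\sol f$, and it is called $s$-injective when it does. Paternain, Salo and Uhlmann \cite{PSU} conjectured that $I_m$ is $s$-injective on every non-trapping manifold with strictly convex boundary; see also the introduction of \cite{MST}.

Most results on this conjecture exclude conjugate points. On simple manifolds it holds for $m=0,1$, for all $m$ under curvature bounds (see \cite{Sh} and the references in \cite{PSU}), and for all $m$ on surfaces \cite{PSU}. Stefanov and Uhlmann \cite{SU04,SU05} proved it for generic simple metrics when $m=2$, and the sharp form of the stability estimate is in \cite{AS}. Ceki\'c and Lefeuvre \cite{CL} proved generic $s$-injectivity for all $m$ in dimension $n\geq3$, allowing hyperbolic trapping but no conjugate points. Two methods do allow conjugate points when $n\geq 3$. The first requires a foliation by strictly convex hypersurfaces \cite{UV,SUV}, which need not exist even on a simple manifold \cite{Am,La}. The second \cite{SU08} requires every covector to be conormal to some geodesic without conjugate points. This fails on open sets of metrics, for instance near a rotationally symmetric ball whose diameters contain interior conjugate pairs. For real-analytic surfaces and $m=0$ the conjecture is proved in \cite{MST}.

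The effect of conjugate points has been studied through the normal operator $I_m^*I_m$. For $m=0$ and fold caustics it is the sum of a pseudodifferential operator ($\Psi$DO) and a Fourier integral operator (FIO) \cite{SU12}. Holman and Uhlmann \cite{HU} extended this to manifolds without singular conjugate pairs, and noted that such pairs do occur generically when $n\geq3$. In these dimensions the decomposition gives microlocal invertibility if the canonical relation of the FIO is a local graph \cite{SU12,HU}; see \cite{JR} for a recent survey. On surfaces, Monard, Stefanov and Uhlmann \cite{MSU} showed that singularities at conjugate points can always be made to cancel. Holman and Krishnan \cite{HK} computed the principal symbols for tensor fields on surfaces and proved cancellation for every $m$. They left higher dimensions open, remarking that cancellation of this type is special to dimension two.

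The purpose of this paper is to treat all $n\geq3$ and $m\geq 0$ with no hypothesis on the conjugate points and no foliation. Within the class of \emph{all} non-trapping metrics with strictly convex boundary we find an open dense set on which singularities do not cancel (Theorem \ref{thm:generic}). Our main result, Theorem \ref{thm:main}, is that on an open dense set one has
\[
C^{-1}\|\sol f\|_{L^2}\leq\|I_mf\|_{H^{1/2}}\leq C\|\sol f\|_{L^2}.
\]
In particular the conjecture of \cite{PSU} is true for generic metrics when $n\geq3$. Density holds within each conformal class, so the result also covers generic isotropic sound speeds. The estimate is not generic on surfaces, by \cite{MSU,HK}.

It is natural to expect that for $n\geq3$ singularities never cancel. We prove that this is false. Theorem \ref{thm:example} gives a non-trapping metric with strictly convex boundary on the three-dimensional ball for which singularities at four points cancel completely in the full data, and no H\"older stability estimate holds. The higher-dimensional examples previously known to us, on spheres and on products (cf.\ \cite{SU12}), either have trapped geodesics or concern only part of the data. We do not know whether such an example exists for $n\geq4$. Our example does not exhibit a kernel, so $s$-injectivity for every metric remains open.

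Section \ref{sec:prelim} contains the preliminaries. Its key notion is the pointwise Bolker condition of \cite{GS,MST}, which constrains a single Jacobi field along a geodesic. In Section \ref{sec:par} we construct a parametrix under this condition, treating the boundary in the manner of \cite{SU04}. In Section \ref{sec:generic} we show that generically every covector satisfies the condition along a dense set of its conormal geodesics, using curvature perturbations as in \cite{KT}, and we then remove the kernel. The idea of perturbing a finite-dimensional kernel and testing on coherent states is taken from \cite{CL}. There it is applied to the second variation of the eigenvalues of a pseudodifferential normal operator; here we use a first order condition on the range of $I_m$. Section \ref{sec:example} contains the example, which is built from Zoll's surfaces of revolution \cite[Chapter 4]{Be}.

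\section{Preliminaries}\label{sec:prelim}

\subsection{The geodesic ray transform}
Let $M$ be a compact connected manifold with boundary, of dimension $n\geq2$. We write $\Gc=\Gc(M)$ for the set of smooth non-trapping metrics on $M$ with strictly convex boundary. It is open in the $C^\infty$ topology. A subset of $\Gc$ is \emph{dense in every conformal class} if, for each $g\in\Gc$, it contains metrics $e^{2\varphi}g$ with $\varphi$ arbitrarily small in $C^\infty(M)$.

Fix $g\in\Gc$. Let $\pi:SM\to M$ be the unit sphere bundle and $\PD_+SM$ the set of strictly outward pointing unit vectors at the boundary. The geodesic $\gamma_v$ with initial velocity $v$ is defined on $[\tau_-(v),\tau_+(v)]$, and we put $F(v)=\dot\gamma_v(\tau_+(v))$. A \emph{weight} for a vector bundle $E\to M$ is a smooth family of linear forms $w(v)$ on $E_{\pi(v)}$, $v\in SM$. For a section $f$ of $E$ and $a\in C_c^\infty(S\Mi)$ we define
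\[
I^wf(v)=\int_{\tau_-(v)}^0w(\dot\gamma_v(t))f(\gamma_v(t))\,\D t,\quad v\in\PD_+SM,
\qquad
L_ah(x)=\int_{S_xM}a(v)h(F(v))\,\D v .
\]
The transform $I_m$ corresponds to the weight $w(v)f=\langle f,v\rangle:=f_{i_1\cdots i_m}v^{i_1}\cdots v^{i_m}$.

We enlarge $M$ to a manifold $M_1$ by adding a thin collar foliated by strictly convex hypersurfaces. Then $g\in\Gc(M_1)$, and geodesics leaving $M$ do not return. Fields in $L^2(M)$ are extended by zero. As in \cite{AS}, Sobolev norms of $I_mf$ are taken on $\PD_+SM_1$, where $I_mf$ has compact support; this only reparametrizes the geodesics. Metrics close to $g$ are extended to $M_1$ by a continuous extension operator, so that they equal $g$ near $\PD M_1$.

\subsection{The solenoidal part}
Let $d$ be the symmetrized covariant derivative and $\delta=-d^*$ the divergence. Every symmetric $m$-tensor field $f\in L^2(M)$ has an orthogonal decomposition
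\[
f=\sol f+du,\qquad \delta\,\sol f=0,\quad u\in H_0^1(M),
\]
with $\|\sol f\|_{H^k}\leq C_k\|f\|_{H^k}$ for $k\geq0$ and $\|u\|_{H^1}\leq C\|\delta f\|_{H^{-1}}$; see \cite[Section 3.3]{Sh} and \cite[Section 2]{HK}. For $m=0$ we have $\sol f=f$, and all terms involving $d$ or $\delta$ are omitted.

Let $Q$ be a properly supported parametrix of the elliptic operator $\delta d$ in $\Mi$, and put
\[
W=\mathrm{Id}-dQ\delta .
\]
Then $\delta W$ is smoothing, and $I_mWf=I_mf$ for $f\in\mathcal E'(\Mi)$. If $f\in L^2(M)$, then $Wf-\sol f$ is smooth in $\Mi$ by elliptic regularity. Thus $Wf$ carries the singularities of the solenoidal part.

We also need Korn's inequality. If $\Omega$ is a relatively compact domain with smooth boundary, $k\geq0$ is an integer, $p\in L^2(\Omega)$ and $dp\in H^k(\Omega)$, then $p\in H^{k+1}(\Omega)$ and
\begin{equation}\label{eq:korn}
\|p\|_{H^{k+1}(\Omega)}\leq C\big(\|dp\|_{H^k(\Omega)}+\|p\|_{L^2(\Omega)}\big).
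\end{equation}
This is a case of Smith's theorem \cite{Sm} on operators whose symbol is injective at every nonzero complex covector. Indeed, the symbol of $d$ multiplies a polynomial by a linear form. In coordinates the principal part of $d$ has constant coefficients independent of $g$, so $C$ is locally uniform in $g$.

\subsection{The canonical relation and visible covectors}
For $\xi\in T_x^*M\setminus0$ let $S_\xi=\{v\in S_xM:\xi(v)=0\}$, a sphere of dimension $n-2$. For $x\in\Mi$ and $v\in S_\xi$ define $\zeta(v,\xi)\in T^*_{F(v)}\PD_+SM$ by $DF|_v^t\,\zeta=D\pi|_v^t\,\xi$. On sections supported in a small interior ball, $I^w$ is an FIO of order $-n/4$ with canonical relation $\{(\zeta(v,\xi);\xi)\}$; see \cite{GS,MSU}. This relation projects submersively to $T^*M$, so the symplectic form has corank $n-2$ on it. By \cite[Theorem 25.3.8]{Ho} and duality,
\begin{equation}\label{eq:map}
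I^w,\ L_a:\ H^s_{\rm comp}\to H^{s+1/2}_{\rm loc}\qquad(s\in\Rb).
\end{equation}
These bounds are locally uniform in $g$, and they also hold microlocally along the canonical relation.

Let $J_{v,\xi}$ be the Jacobi field along $\gamma_v$ with $J_{v,\xi}(0)=0$ and $D_tJ_{v,\xi}(0)=\sharp_g\xi$. Tangent vectors to $\PD_+SM$ at $F(v)$ correspond to normal Jacobi fields $Y$ along $\gamma_v$. The value of $\zeta(v,\xi)$ on $Y$ is
\[
\xi(Y(0))=\langle D_tJ_{v,\xi},Y\rangle_g-\langle J_{v,\xi},D_tY\rangle_g .
\]
The Wronskian on the right is independent of $t$ and nondegenerate on normal Jacobi fields. Hence
\begin{equation}\label{eq:mirror}
\zeta(v,\xi)=\zeta(\dot\gamma_v(t),\eta)\iff J_{v,\xi}(t)=0\ \text{ and }\ D_tJ_{v,\xi}(t)=\sharp_g\eta .
\end{equation}

\begin{definition}
A direction $v\in S_\xi$ is \emph{free} for $\xi\in T^*M\setminus0$ if $J_{v,\xi}$ has no zero in $[\tau_-(v),\tau_+(v)]\setminus\{0\}$. A covector is \emph{visible} if it has a free direction. We write $\Vc=\Vc(M)$ for the set of $g\in\Gc$ for which every covector is visible. We write $\Vc_\infty\subset\Vc$ for the set of $g\in\Gc$ for which the free directions are dense in $S_\xi$ for every $\xi$.
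\end{definition}

A geodesic with a free direction may have any number of conjugate points, of any type.

\begin{lemma}\label{lem:open}
Freeness is an open condition on $(g,\xi,v)$, and $\Vc$ is open. If the collar is thin enough, a given compact set of free pairs $(\xi,v)$ remains free in $M_1$, and a given $g\in\Vc(M)$ lies in $\Vc(M_1)$.
\end{lemma}

\begin{proof}
The times $\tau_\pm$ are continuous in $(g,v)$. The nonzero zeros of $J_{v,\xi}$ are bounded away from $0$ in terms of a curvature bound. So a limit of directions that are not free is not free. Openness of $\Vc$ follows by compactness of the cosphere bundle. For the last assertion, pull $g$ back by a diffeomorphism $M\to M_1$ close to the inclusion.
\end{proof}

\section{The localized normal operator and a parametrix}\label{sec:par}

We avoid the conjugate part of the normal operator by backprojecting only over free directions.

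\begin{lemma}\label{lem:normal}
Let $(x_0,\xi_0)\in T^*\Mi\setminus0$ and $a\in C_c^\infty(S\Mi)$. Suppose that every $v\in S_{\xi_0}\cap\supp a$ is free for $\xi_0$. Then $L_aI^w=\Psi+R$, where $\Psi$ is a classical $\Psi$DO of order $-1$ with principal symbol
\begin{equation}\label{eq:symbol}
\sigma(x,\xi)=\frac{2\pi}{|\xi|_g}\int_{S_\xi}a(v)w(v)\,\D v,
\end{equation}
and $BR$ is smoothing for every properly supported $\Psi$DO $B$ with microsupport in a small conic neighbourhood of $(x_0,\xi_0)$. This neighbourhood, and the bounds on the symbol of $\Psi$ and the kernel of $BR$, are locally uniform in $g$.
\end{lemma}

\begin{proof}
We have
\[
L_aI^wf(x)=\int_{S_xM}\int a(v)\,w(\dot\gamma_v(t))f(\gamma_v(t))\,\D t\,\D v .
\]
Let $\chi(t)$ be a cutoff with small support, equal to $1$ near $0$. Define $\Psi$ and $R$ by inserting $\chi$ and $1-\chi$, respectively. The standard calculation in polar coordinates \cite[Section 4]{FSU} shows that $\Psi$ is a classical $\Psi$DO of order $-1$ with principal symbol \eqref{eq:symbol}.

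Localize the kernel of $R$ to coordinate patches in both variables. Its Fourier transform at $(\xi,-\eta)$ is the integral over $(v,t)\in SM\times\Rb$ of $e^{\I\phi}$ times a smooth amplitude, where
\[
\phi(v,t)=\eta\cdot\gamma_v(t)-\xi\cdot\pi(v).
\]
The amplitude is compactly supported in $\{v\in\supp a,\ t\neq0\}$. At a critical point of $\phi$ we have $\eta(\dot\gamma_v(t))=\xi(v)=0$, and $\eta(Y(t))=\xi(Y(0))$ for all normal Jacobi fields $Y$. If $\xi=0$, this forces $\eta=0$. If $\pi(v)=x_0$ and $\xi$ is a positive multiple of $\xi_0$, it gives $J_{v,\xi_0}(t)=0$ by \eqref{eq:mirror}, contrary to the hypothesis.

By compactness, $|\D\phi|\geq c(|\xi|+|\eta|)$ for $\pi(v)$ near $x_0$, $\xi$ in a cone around $\xi_0$, all $\eta$, and all metrics near $g$. Integration by parts gives rapid decay in $(\xi,\eta)$ there, uniformly in the metric. This proves the assertion about $BR$.
\end{proof}

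\begin{theorem}\label{thm:micro}
Let $g\in\Gc$, $m\geq0$ and $s\in\Rb$, and let $v_0$ be free for $(x_0,\xi_0)\in T^*\Mi\setminus0$. For a symmetric $m$-tensor field $f\in\mathcal E'(\Mi)$,
\[
I_mf\in H^{s+1/2}\ \text{microlocally at }\zeta(v_0,\xi_0)\iff Wf\in H^s\ \text{microlocally at }(x_0,\xi_0).
\]
\end{theorem}

\begin{proof}
By \eqref{eq:mirror}, $\xi_0$ is the only covector related to $\zeta(v_0,\xi_0)$. Since $I_mf=I_mWf$, the implication from right to left follows from \eqref{eq:map}.

For the converse take $a_0\geq0$ supported close to $v_0$, with $a_0(v_0)>0$. Apply Lemma \ref{lem:normal} to $I_m$ and the tensor-valued function $a=a_0\,v_{i_1}\cdots v_{i_m}$. For a symmetric tensor $e$ at $x_0$,
\[
\langle\sigma(x_0,\xi_0)e,\bar e\rangle_g=\frac{2\pi}{|\xi_0|_g}\int_{S_{\xi_0}}a_0(v)\,|\langle e,v\rangle|^2\,\D v .
\]
If this vanishes, the homogeneous polynomial $\langle e,\cdot\rangle$ vanishes on an open subset of $\ker\xi_0$, hence on all of $\ker\xi_0$. If the contraction of $e$ with $\sharp_g\xi_0$ also vanishes, then $e=0$. So the pair $(\Psi,\delta)$ has injective principal symbol at $(x_0,\xi_0)$.

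Take $B$ as in Lemma \ref{lem:normal}, of order $0$ and elliptic at $(x_0,\xi_0)$. A microlocal left parametrix gives $B'=P_1B\Psi+P_2\delta$ modulo a smoothing operator. Here $P_1$ and $P_2$ have orders $1$ and $-1$, and $B'$ has order $0$ and is elliptic at $(x_0,\xi_0)$. We apply this to $Wf$. As $\delta W$ and $BR$ are smoothing,
\begin{equation}\label{eq:par}
B'Wf=P_1BL_aI_mf+Kf,\qquad K\text{ smoothing}.
\end{equation}
If $\supp a_0$ and the microsupport of $B$ are small enough, $BL_a$ involves only covectors at which $I_mf\in H^{s+1/2}$. The right side of \eqref{eq:par} is then in $H^s$ by \eqref{eq:map}.
\end{proof}

Next we pass to fields whose support may reach the boundary.

\begin{lemma}\label{lem:fred}
Let $g\in\Vc$. There is a constant $C$, locally uniform in $g$, such that
\begin{equation}\label{eq:fred}
\|\sol f\|_{L^2(M)}\leq C\big(\|I_mf\|_{H^{1/2}}+\|f\|_{H^{-1}(M_1)}\big),\qquad f\in L^2(M).
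\end{equation}
If $I_mf=0$, then $f=f_0+du$ with $u\in H^1_0(M)$ and $f_0\in C^\infty(M_1)$ supported in $M$.
\end{lemma}

\begin{proof}
By Lemma \ref{lem:open} we may assume that $g\in\Vc(M_1)$. We take $Q$ and $W$ on $M_1$. The fields $Wf$ are supported in a fixed compact set, and finitely many identities \eqref{eq:par} cover the cosphere bundle over it. Therefore
\[
\|Wf\|_{L^2(M_1)}\leq C\big(\|I_mf\|_{H^{1/2}}+\|f\|_{H^{-1}(M_1)}\big).
\]
The same cutoffs work for all nearby metrics, with uniform ellipticity constants. Together with the uniformity in Lemma \ref{lem:normal} and \eqref{eq:map}, this makes $C$ locally uniform.

Put $p=Q\delta f\in H^1(M_1)$. Then $f=Wf+dp$ and $\|p\|_{L^2}\leq C\|f\|_{H^{-1}}$. On the collar $\Omega=M_1^{\rm int}\setminus M$ we have $dp=-Wf$. Extend $p|_\Omega$ to a field $\tilde p$ on $M_1$, using an extension operator bounded on every $H^k$. By \eqref{eq:korn},
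\[
\|\tilde p\|_{H^1(M_1)}\leq C\big(\|Wf\|_{L^2}+\|f\|_{H^{-1}}\big).
\]
Now $u=p-\tilde p\in H_0^1(M)$, and $f_0:=f-du=Wf+d\tilde p$. Since $\|\sol f\|_{L^2}\leq\|f_0\|_{L^2}$, we obtain \eqref{eq:fred}. If $I_mf=0$, then $Wf$ is smooth by Theorem \ref{thm:micro}. Then $\tilde p$ is smooth by \eqref{eq:korn}, and so is $f_0$.
\end{proof}

For fixed $m$, let $\Kc(g)$ be the space of solenoidal $f\in L^2(M)$ with $I_mf=0$, and let $\kappa(g)=\dim\Kc(g)$.

\begin{lemma}\label{lem:kernel}
The function $\kappa$ is finite and upper semicontinuous on $\Vc$. Suppose that $g_j\to g$ in $\Vc$ and $\kappa(g_j)=\kappa(g)$ for all $j$; the constant sequence is allowed. Then there is $C$ such that, for large $j$,
\begin{equation}\label{eq:unif}
\|f\|_{L^2}\leq C\|I_m^{g_j}f\|_{H^{1/2}}\quad\text{for all $g_j$-solenoidal $f$ orthogonal to $\Kc(g_j)$.}
\end{equation}
\end{lemma}

\begin{proof}
The inclusion $L^2(M)\subset H^{-1}(M_1)$ is compact, so $\kappa$ is finite by \eqref{eq:fred}.

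Let $g_j\to g$. Suppose that $E_j$ are $k$-dimensional spaces of $g_j$-solenoidal fields on which the norm of $I_m^{g_j}:L^2\to H^{1/2}$ tends to $0$. We claim that $\kappa(g)\geq k$. Along a subsequence, orthonormal bases of $E_j$ converge weakly in $L^2$ and strongly in $H^{-1}$. The limits lie in $\Kc(g)$. For large $j$, \eqref{eq:fred} gives $\|f\|_{L^2}\leq2C\|f\|_{H^{-1}}$ on $E_j$, so the limits are linearly independent. This proves the claim.

Taking $E_j\subset\Kc(g_j)$ gives upper semicontinuity. If \eqref{eq:unif} failed, then along a subsequence there would be solenoidal unit vectors $f_j\perp\Kc(g_j)$ with $\|I^{g_j}_mf_j\|_{H^{1/2}}\to0$. The spaces $E_j=\Kc(g_j)\oplus\mathbb Cf_j$ would give $\kappa(g)\geq\kappa(g)+1$.
\end{proof}

\section{Recovery of singularities and $s$-injectivity for generic metrics}\label{sec:generic}

For prescribed $\xi$ and $v$, the equation $J_{v,\xi}(t)=0$ imposes $n-1$ conditions on the single unknown $t$. When $n\geq3$ it is overdetermined, and imposing it for many directions $v$ at once exhausts the freedom in $\xi$. This count leads to the following theorem.

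\begin{theorem}\label{thm:generic}
Let $n\geq3$. Then $\Vc_\infty$, and hence the open set $\Vc$, is dense in every conformal class. For $g\in\Vc$, $m\geq0$, $s\in\Rb$ and every symmetric $m$-tensor field $f\in\mathcal E'(\Mi)$, we have $I_mf\in H^{s+1/2}$ if and only if $Wf\in H^s$.
\end{theorem}

\begin{proof}
The last statement follows from Theorem \ref{thm:micro} and \eqref{eq:map}. To prove density, fix $g\in\Gc$ and let $\mathcal O$ be the open set of real $\varphi\in C^\infty(M_1)$ with $e^{2\varphi}g\in\Gc(M_1)$. Cover the $g$-cosphere bundle of $M_1^{\rm int}$ by countably many open sets $U$ over which the hyperplanes $\ker\xi$ have a smooth $g$-orthonormal frame. Fix a countable dense subset of $S^{n-2}$. Through the frame, each of its points defines a section $V(\xi)\in S_\xi$ over $U$.

Put $N=2n$, and fix $U$ and $N$ such sections $V_1,\dots,V_N$. For the metric $e^{2\varphi}g$, let $\gamma_i$ be the maximal geodesic with initial velocity $V_i(\xi)$. Let $J_i$ be the Jacobi field along it with initial data $(0,\sharp_g\xi)$. Parallel transport back to $t=0$ takes $J_i(t)$ into $V_i(\xi)^\perp$, which we identify with $\Rb^{n-1}$ by means of the frame and $\sharp_g\xi$. Consider
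\[
\Jc(\varphi;\xi,t_1,\dots,t_N)=\big(J_1(t_1),\dots,J_N(t_N)\big)\in\Rb^{N(n-1)}.
\]
We define it on the open subset of $\mathcal O\times U\times(\Rb\setminus0)^N$ where each $\gamma_i(t_i)$ lies in $M_1^{\rm int}$ and the $\gamma_i$ are distinct as unoriented geodesics.

We first show that $D_\varphi\Jc$ is surjective at each zero of $\Jc$. Fix $i$. The geodesics have finitely many intersections and self-intersections. So there is an interval $\Delta$ between $0$ and $t_i$ such that $\gamma_i(\Delta)$ contains none of these points, and such that for $s\in\Delta$ we have $J_i(s)\neq0$ and $\gamma_i(s)$ is not conjugate to $\gamma_i(t_i)$. Let $S(s)$ be a smooth family of symmetric matrices compactly supported in $\Delta$. In Fermi coordinates $(s,y)$ put $\psi=\frac12\langle S(s)y,y\rangle$, cut off to a thin tube around $\gamma_i(\Delta)$.

Replacing $\varphi$ by $\varphi+\epsilon\psi$ changes neither the metric nor its Christoffel symbols along any $\gamma_j$, and it does not change $J_j$ for $j\neq i$. It subtracts $\epsilon c S(s)$ from the curvature matrix in the normal Jacobi equation along $\gamma_i$, where $c=|\dot\gamma_i|^2$. By variation of constants,
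\[
\frac{\D}{\D\epsilon}\Big|_{\epsilon=0}J_i(t_i)=c\int_\Delta G(s)S(s)J_i(s)\,\D s .
\]
Here $G(s)y$ is the value at $t_i$ of the normal Jacobi field with data $(0,y)$ at $s$. On $\Delta$ the matrix $G(s)$ is invertible. Since $J_i(s)\ne0$, the product $S(s)J_i(s)$ can be any smooth vector function compactly supported in $\Delta$. Surjectivity follows.

Near each zero, therefore, the derivative of $\Jc$ along some fixed subspace $E\subset C^\infty(M_1)$ of dimension $N(n-1)$ is invertible. The zero set is covered by countably many neighbourhoods $\mathcal B\times Z$ on which this holds, with $\mathcal B\subset\mathcal O$ closed and $Z$ compact. The set of $\varphi\in\mathcal B$ for which $\Jc(\varphi;\cdot)$ has a zero in $Z$ is closed. Over each affine space $\varphi+E$, the zeros in $\mathcal B\times Z$ lie in a manifold of dimension
\[
2n-1+N<N(n-1)=\dim E,
\]
where we used $n\geq3$. Their projection to $\varphi+E$ has measure zero. The closed set above therefore has empty interior.

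There are countably many choices of $U,V_1,\dots,V_N$. By Baire's theorem there are arbitrarily small $\varphi$ for which none of the maps $\Jc(\varphi;\cdot)$ has a zero. Take such a $\varphi$, and suppose that some nonempty open subset of some $S_\xi$, $\xi\in T^*M\setminus0$, contains no free direction for $e^{2\varphi}g$. As $n\geq3$, it contains infinitely many of the directions $V(\xi)$. A maximal geodesic passes through a given point only finitely often, so $N$ of these directions lie on distinct geodesics. They give a zero of $\Jc(\varphi;\cdot)$, a contradiction. Hence $e^{2\varphi}g|_M\in\Vc_\infty$.
\end{proof}

For $g\in\Vc$ the only remaining obstruction is the finite-dimensional space $\Kc(g)$. The next lemma shows that it cannot persist under conformal perturbations.

\begin{lemma}\label{lem:persist}
Let $n\geq3$ and $g\in\Vc_\infty$. If $\kappa$ is constant on a neighbourhood of $g$ in its conformal class, then $\kappa(g)=0$.
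\end{lemma}

\begin{proof}
By Lemma \ref{lem:fred} it suffices to consider $f\in C^\infty(M_1)$ supported in $M$ with $I_mf=0$, and to show that $f$ is potential. Identify vectors and covectors by $g$. Let $X$ be the Hamilton vector field of $H(x,p)=\frac12|p|_g^2$, and put
\[
u(x,p)=\int_0^{\tau_+(p)}\langle f,\dot\gamma_p(t)\rangle\,\D t,\qquad (x,p)\in T^*M_1^{\rm int}\setminus0 .
\]
Then $u$ is smooth and $Xu=-\langle f,p\rangle$. Because $I_mf=0$, the function $u$ vanishes for $x\notin M$, and $u(x,-p)=(-1)^{m-1}u(x,p)$. Define a weight on $1$-forms by $w(v)\xi=\xi\cdot\PD_pu(x,v)$.

\emph{Step 1: a range condition.} We claim that for every $\varphi\in C_c^\infty(\Mi)$ there is a symmetric $m$-tensor field $q_\varphi\in L^2(M)$ with
\begin{equation}\label{eq:range}
I^w(\D\varphi)=I_mq_\varphi,\qquad\|q_\varphi\|_{L^2}\leq C\|\D\varphi\|_{L^2}.
\end{equation}
We may assume that $\varphi$ is real. The metric $g_s=(1+s\varphi)^{-1}g$ has Hamiltonian $(1+s\varphi)H$, and its Hamilton vector field $X_s$ satisfies
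\[
X_su=-(1+s\varphi)\langle f,p\rangle-sH\,\D\varphi\cdot\PD_pu .
\]
The left side integrates to zero along every maximal $g_s$-geodesic of $M_1$. The first term on the right is a homogeneous polynomial of degree $m$ in $p$. It is thus a symmetric $m$-tensor field supported in $M$, evaluated on the $g_s$-velocity. Let $h_s$ be the function on $\PD_+SM_1$ obtained by integrating $2H\,\D\varphi\cdot\PD_pu$ along the unit speed $g_s$-geodesics. We conclude that $h_s\in I_m^{g_s}(L^2(M))$ for small $s\neq0$.

As $s\to0$, we have $h_s\to I^w(\D\varphi)$ in $C^\infty$, with supports in a fixed compact set. Since $\kappa(g_s)=\kappa(g)$, \eqref{eq:unif} provides preimages of $h_s$ that are bounded in $L^2(M)$ along a sequence $s\to0$. A weak limit $q_\varphi$ satisfies $I_mq_\varphi=I^w(\D\varphi)$. We may take $q_\varphi$ solenoidal and orthogonal to $\Kc(g)$. Then \eqref{eq:unif} for $g$ and \eqref{eq:map} give the bound in \eqref{eq:range}.

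\emph{Step 2: testing on coherent states.} Fix a unit covector $\xi_0$ at $x_0\in\Mi$. Let $b$ be a smooth function on $S_{\xi_0}$, compactly supported in the open set of free directions, such that
\begin{equation}\label{eq:orth}
\int_{S_{\xi_0}}b(v)\langle e,v\rangle\,\D v=0\quad\text{for every symmetric $m$-tensor $e$ at $x_0$.}
\end{equation}
Extend $b$ to $a\in C_c^\infty(S\Mi)$ with $S_{\xi_0}\cap\supp a=\supp b$. After shrinking the collar, which does not affect \eqref{eq:range}, these directions are free in $M_1$.

In normal coordinates at $x_0$ put $e_\lambda(x)=\lambda^{n/4}\chi(\lambda^{1/2}x)e^{\I\lambda x\cdot\xi_0}$, where $\chi\in C_c^\infty(\Rb^n)$ and $\|\chi\|_{L^2}=1$. For a classical $\Psi$DO $P$ of order $k$ one has $\lambda^{-k}Pe_\lambda=\sigma_P(x_0,\xi_0)e_\lambda+o(1)$ in $L^2$ as $\lambda\to\infty$. Moreover $Pe_\lambda=O(\lambda^{-\infty})$ if $(x_0,\xi_0)$ is outside the microsupport of $P$. In Lemma \ref{lem:normal}, take $B$ microlocally equal to the identity at $(x_0,\xi_0)$. Then
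\[
R^*e_\lambda=(BR)^*e_\lambda+R^*(\mathrm{Id}-B^*)e_\lambda=O(\lambda^{-\infty})\quad\text{in }L^2(M).
\]
So for any weight $w'$ and any bounded family $q_\lambda$ in $L^2(M)$,
\begin{equation}\label{eq:test}
\lambda\,(L_aI^{w'}q_\lambda,e_\lambda)_{L^2}=(\sigma'q_\lambda,e_\lambda)_{L^2}+o(1),\qquad\sigma'=2\pi\int_{S_{\xi_0}}b\,w'\,\D v .
\end{equation}

Use \eqref{eq:range} with $\varphi=\lambda^{-1}e_\lambda$. Then $\D\varphi=\I e_\lambda\xi_0+o(1)$ in $L^2$, and the fields $q_\varphi$ are bounded. Apply \eqref{eq:test} to both sides of $I^w(\D\varphi)=I_mq_\varphi$. For the weight of $I_m$ we have $\sigma'=0$ by \eqref{eq:orth}. Hence
\[
\int_{S_{\xi_0}}b(v)\;\xi_0\cdot\PD_pu(x_0,v)\,\D v=0 .
\]
This holds for all $b$ subject to the finitely many linear conditions \eqref{eq:orth}. It follows that there is a single tensor $e$ with $\xi_0\cdot\PD_pu(x_0,v)=\langle e,v\rangle$ for all free $v$. As $g\in\Vc_\infty$, this identity holds on all of $S_{\xi_0}$.

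\emph{Step 3: spherical harmonics.} Let $\mathcal Y$ be the space of smooth functions on $S^{n-1}$ whose normal derivative along each equator is the restriction of a polynomial of degree at most $m$. By Step 2, $u(x_0,\cdot)\in\mathcal Y$. The space $\mathcal Y$ is closed and rotation invariant, so it contains the spherical harmonic components of its elements. By irreducibility, if it contains one nonzero harmonic of degree $k\geq1$, it contains all of them. One of them is $v_n(v_1+\I v_2)^{k-1}$. Its normal derivative on $\{v_n=0\}$ is $(v_1+\I v_2)^{k-1}$, a nonzero harmonic of degree $k-1$ on $S^{n-2}$. Hence $k\leq m+1$.

On $SM_1^{\rm int}$ we therefore have $u=u_{m+1}+u_{m-1}+\cdots$, where $u_k$ is a harmonic of degree $k$ in each fibre. Now $Xu_k$ has components of degrees $k\pm1$ only, and $Xu$ has degree at most $m$. So the component of $Xu_{m+1}$ of degree $m+2$ vanishes. This says that $u_{m+1}$ is a trace-free conformal Killing tensor field. On a connected manifold, such a field is zero if it vanishes on a nonempty open set \cite{DS}. As $u$ vanishes outside $M$, we get $u_{m+1}=0$.

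If $m=0$, then $u=0$ and $f=0$. Otherwise $u(x,v)=\langle\tilde u(x),v\rangle$ for a smooth symmetric $(m-1)$-tensor field $\tilde u$ supported in $M$, and $f=-d\tilde u$.
\end{proof}

We can now prove the main result.

\begin{theorem}\label{thm:main}
Let $n\geq3$ and $m\geq0$. There is an open set $\Gc_m\subset\Gc$, dense in every conformal class, such that for $g\in\Gc_m$ the transform $I_m$ is $s$-injective and
\begin{equation}\label{eq:stab}
C^{-1}\|\sol f\|_{L^2(M)}\leq\|I_mf\|_{H^{1/2}}\leq C\|\sol f\|_{L^2(M)},\qquad f\in L^2(M).
\end{equation}
The constant $C$ is locally uniform in $g$. In particular, on a residual subset of $\Gc$ the transforms $I_m$, $m\geq0$, are all $s$-injective and stable.
\end{theorem}

\begin{proof}
Put $\Gc_m=\{g\in\Vc:\kappa(g)=0\}$. This set is open by Lemmas \ref{lem:open} and \ref{lem:kernel}. The estimate \eqref{eq:stab} and its local uniformity follow from \eqref{eq:unif}, \eqref{eq:map} and the identity $I_mf=I_m\sol f$.

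Let $\mathcal U\subset\Gc$ be a nonempty relatively open subset of a conformal class. By Theorem \ref{thm:generic}, $\mathcal U\cap\Vc$ is nonempty and relatively open. By upper semicontinuity, so is the subset of $\mathcal U\cap\Vc$ on which $\kappa$ takes its least value. This subset contains a metric in $\Vc_\infty$, again by Theorem \ref{thm:generic}. By Lemma \ref{lem:persist} the least value is $0$, so $\mathcal U$ meets $\Gc_m$.
\end{proof}

\section{Cancellation of singularities in three dimensions}\label{sec:example}

We now show that neither the recovery of singularities in Theorem \ref{thm:generic} nor the estimate \eqref{eq:stab} extends to all of $\Gc$.

\begin{theorem}\label{thm:example}
On the closed three-dimensional ball $M$ there is a smooth non-trapping metric with strictly convex boundary such that the following hold for every $m\geq0$.
\begin{enumerate}
\item[(a)] There is a bounded symmetric $m$-tensor field $f$, compactly supported in $\Mi$, such that $I_mf\in C^\infty(\PD_+SM)$ but $\sol f\notin H^{1/2}_{\rm loc}(\Mi)$.
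\item[(b)] There are smooth solenoidal fields $f_\lambda$ such that, as $\lambda\to\infty$, we have $\|f_\lambda\|_{L^2}\to1$, $\|f_\lambda\|_{H^k}=O(\lambda^k)$ and $\|I_mf_\lambda\|_{H^k}=O(\lambda^{-\infty})$ for every $k\geq0$.
\end{enumerate}
\end{theorem}

We first construct a non-trapping surface with non-convex boundary on which exact cancellation occurs. We then place it inside a convex ball as a totally geodesic sheet.

\subsection{A non-trapping surface}
Let $\varepsilon=1/100$ and $\alpha=2\pi\varepsilon$. Choose $h\in C^\infty([0,\pi])$ with $h(\pi-r)=-h(r)$, such that $h=\varepsilon$ near $0$, $0\leq h\leq\varepsilon$ on $[0,\pi/2]$, and $h=0$ on $[\frac1{10},\pi-\frac1{10}]$. Consider the metric
\[
\bar g=(1+h(r))^2\,\D r^2+\sin^2r\,\D\theta^2
\]
on the surface $\Sigma$ formed by the following three pieces:
\begin{align*}
&\text{the northern cap}&& 0\leq r\leq\pi/4,&&\theta\in\Rb/(2\pi+\alpha)\Zb,\\
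&\text{the strip}&&\pi/4\leq r\leq3\pi/4,&&-1\leq\theta\leq\pi+1,\\
&\text{the southern cap}&&3\pi/4\leq r\leq\pi,&&\theta\in\Rb/(2\pi-\alpha)\Zb .
\end{align*}
The strip is glued to each cap by the coordinate $\theta$. Near the poles, the caps are round spheres of radii $1+\varepsilon$ and $1-\varepsilon$, so $\bar g$ is smooth. The same formulae with slightly larger ranges define an open disc containing $\Sigma$. We identify this disc with an open subset of $S^2$, and extend $\bar g$ from a neighbourhood of $\Sigma$ to a smooth metric on $S^2$.

Let $\Phi_t$ be the geodesic flow. The Clairaut integral $b=\dot\theta\sin^2r$ is constant along unit speed geodesics in $\Sigma$. Let $o$ be the point $(\pi/2,0)$ of the strip, and define local isometries of the strip by
\[
T(r,\theta)=(r,\theta+\alpha),\qquad A(r,\theta)=(\pi-r,\theta+\pi).
\]
They commute near $o$, and their differentials $T_*$ and $A_*$ preserve $b$.

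\begin{lemma}\label{lem:surface}
No geodesic stays in $\Sigma$ for all $t\in\Rb$. Moreover, if $D$ is a small disc centred at $o$ and $v$ is a unit vector, then:
\begin{enumerate}
\item[(i)] if $v$ is based in $D\cup TD$ and $|b(v)|\geq\frac1{10}$, then $A_*v=\Phi_t(v)$ with $t=\pi$ or $t=-\pi$;
\item[(ii)] if $v$ is based in $D\cup AD$ and $|b(v)|\leq\frac15$, then $T_*v=\Phi_t(v)$ with $t=2\pi$ or $t=-2\pi$.
\end{enumerate}
In each case $t$ can be chosen locally constant in $v$, and so that the geodesic arc from $v$ to $\Phi_t(v)$ lies in the interior of $\Sigma$.
\end{lemma}

\begin{proof}
The equator $r=\pi/2$ leaves $\Sigma$. Any other geodesic makes alternate northern and southern excursions from the equator for as long as it stays in $\Sigma$. We have $(1+h)^2\dot r^2=1-b^2/\sin^2r$. For $b\neq0$, the duration of a northern excursion and the angle it sweeps are therefore
\[
2\int_{\arcsin|b|}^{\pi/2}\frac{(1+h)\sin r\,\D r}{\sqrt{\sin^2r-b^2}}=\pi+\ell,\qquad
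2\int_{\arcsin|b|}^{\pi/2}\frac{(1+h)\,|b|\,\D r}{\sin r\sqrt{\sin^2r-b^2}}=\pi+\beta .
\]
Here $\ell$ and $\beta$ are the contributions of $h$, and $0\leq\beta\leq\alpha/2$. As $h$ is odd about $\pi/2$, a southern excursion has duration $\pi-\ell$ and sweeps the angle $\pi-\beta$. The same holds for $b=0$ with $\beta=\alpha/2$, since passing through a pole changes $\theta$ by half a period. Let $\varsigma$ be the sign of $b$, with $\varsigma=1$ if $b=0$.

Consider two consecutive excursions in $\Sigma$. Together they take time $2\pi$. Let $\Delta_N$ and $\Delta_S$ be the increments of the strip coordinate $\theta\in[-1,\pi+1]$ over the northern and the southern one. Then $\Delta_N\equiv\varsigma(\pi+\beta)$ modulo $2\pi+\alpha$, and $\Delta_S\equiv\varsigma(\pi-\beta)$ modulo $2\pi-\alpha$. Both have modulus at most $\pi+2$, so
\[
\varsigma\Delta_N\in\{\pi+\beta,\ -\pi+\beta-\alpha\},\qquad\varsigma\Delta_S\in\{\pi-\beta,\ -\pi-\beta+\alpha\}.
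\]
Also $|\Delta_N+\Delta_S|\leq\pi+2$, so the two increments have opposite signs. In both possible cases,
\begin{equation}\label{eq:drift}
\Delta_N+\Delta_S=\alpha\operatorname{sgn}\Delta_N .
\end{equation}
Along a geodesic that stays in $\Sigma$ the signs of the increments alternate, so all its northern increments have the same sign. By \eqref{eq:drift}, the values of $\theta$ at every second crossing of the equator form an arithmetic progression with step $\pm\alpha$. They cannot remain in $[-1,\pi+1]$. This proves the first assertion.

In case (i) the geodesic has $\sin r\geq\frac1{10}$, so $h=0$ along it. Follow it for time $\pi$ in the direction of increasing $\theta$. The arc is half of a great circle in the round region $\frac1{10}<r<\pi-\frac1{10}$, $-1<\theta<\pi+1$. It ends at the antipodal vector $A_*v$.

In case (ii) we have $|\D\theta/\D r|\leq0.42$ in the strip. So $\theta$ changes by less than $1/3$ between the equator and either cap. Suppose first that $v$ is based on the equator in $D$, and follow the geodesic in the northward time direction. It enters the northern cap through the strip. By the formulae above, it leaves that cap within $\alpha+1/3$ of $\theta(v)+\pi$, modulo the period. It therefore re-enters the strip, crosses it, and enters the southern cap. It leaves that cap within $\alpha+1/3$ of $\theta(v)$ and returns to the equator. The whole arc lies in the interior of $\Sigma$, and $\Delta_N>0$. By \eqref{eq:drift} and the conservation of $b$, it ends at $T_*v$.

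If $v$ is based on the equator in $AD$, follow the southward time direction. The same argument gives $\Delta_S<0<\Delta_N$, and the arc again ends at $T_*v$. A general $v$ reaches the equator after a short positive or negative time, and $T_*$ commutes with the flow in the strip. This proves (ii).
\end{proof}

\subsection{The metric on the ball}

\begin{lemma}\label{lem:ball}
The closed three-dimensional ball $M$ carries a metric $g\in\Gc$ such that, for some $\rho>0$, its interior contains an open set isometric to
\[
\big(\Sigma^{\rm int}\times(-\rho,\rho),\ \D z^2+\cos^2z\;\bar g\big).
\]
\end{lemma}

\begin{proof}
Choose $q\in C^\infty(S^2)$ with $0\leq q\leq1$ and $q^{-1}(0)=\Sigma$. Use polar coordinates $(x,z)\in S^2\times(-2,\frac12]$ on $M$, with the centre at $z=-2$. Let $g_0=\D z^2+k_z$, where
\[
k_z=(1+zq+z^3)\,\bar g\qquad\text{for }|z|\leq\tfrac12 .
\]
For $z\leq-\frac12$, continue $k_z$ smoothly so that $\PD_zk_z$ is positive definite and $k_z$ is $(z+2)^2$ times the round metric near $z=-2$. This is possible because the latter metrics are smaller than $k_{-1/2}$ when $z+2$ is small, and positive definite forms make up a convex cone. Then $g_0$ is smooth on $M$. The form $\PD_zk_z$ vanishes on $\Sigma\times\{0\}$ and is positive definite elsewhere. In particular $\PD M$ is strictly convex.

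Along a $g_0$-geodesic, $\ddot z=\frac12\PD_zk_z(\dot x,\dot x)\geq0$. Thus the smooth function $(z+2)^2$ is convex along geodesics. On a geodesic that stays in $M$ for all $t\in\Rb$ it is bounded, hence constant. Such a geodesic would have $\PD_zk_z(\dot x,\dot x)=0$, so it would be a $\bar g$-geodesic in $\Sigma\times\{0\}$. By Lemma \ref{lem:surface} there is none.

Let $\chi\in C_c^\infty(-2,2)$ be equal to $1$ on $[-1,1]$. For small $\rho>0$ put
\[
g_\rho=g_0+\chi(z/\rho)\,(\cos^2z-1-z^3)\,\bar g .
\]
This metric has the required form on $\Sigma\times(-\rho,\rho)$, and it equals $g_0$ near $\PD M$. Since $\cos^2z-1-z^3=O(z^2)$, we have $g_\rho\to g_0$ in $C^1$ as $\rho\to0$. So the Christoffel symbols converge uniformly.

Suppose that $g_\rho$ were trapping for a sequence $\rho\to0$. Then $M$ would contain unit speed $g_\rho$-geodesics defined on $[-1/\rho,1/\rho]$. By the Arzel\`a--Ascoli theorem, a subsequence would converge in $C^1_{\rm loc}$ to a $g_0$-geodesic in $M$ defined on $\Rb$. This was just excluded. Hence $g=g_\rho$ is non-trapping for small $\rho$.
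\end{proof}

\subsection{Proof of Theorem \ref{thm:example}}
We use the metric of Lemma \ref{lem:ball}, and extend the local isometries by
\[
T(x,z)=(Tx,z),\qquad A(x,z)=(Ax,-z).
\]
Consider a unit speed geodesic of $\D z^2+\cos^2z\,\bar g$ whose initial values of $z$ and $\dot z$ are small. It has the form $(c(s(t)),z(t))$, where $c$ is a unit speed $\bar g$-geodesic, $s$ is increasing, and $(s,z)$ is a geodesic of the round metric $\D z^2+\cos^2z\,\D s^2$. Therefore $|z|$ stays below $\rho$, and
\[
s(t+\pi)=s(t)+\pi,\qquad z(t+\pi)=-z(t),
\]
as long as $c$ stays in $\Sigma^{\rm int}$. For the initial vector $v$, let $b(v)$ be the Clairaut integral of $c$. It follows that there are a small ball $B$ around $(o,0)$ and $\rho'>0$ such that statements (i) and (ii) of Lemma \ref{lem:surface} hold for the geodesic flow of $g$, with $B$ in place of $D$, for unit vectors with $|\dot z|\leq\rho'$. We take $B$ so small that $B$, $TB$, $AB$ and $TAB$ are disjoint.

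Let $f_0$ be a bounded symmetric $m$-tensor field compactly supported in $B$. Writing $T_*$ and $A_*$ also for push-forward, put
\begin{equation}\label{eq:ghost}
f=(1-T_*)(1-A_*)f_0 .
\end{equation}
We regard tensor fields as functions on $SM$. Let $\omega=\omega(\dot z)$ be an even cutoff, equal to $1$ near $0$ and supported in $|\dot z|\leq\rho'$. Let $\psi=\psi(b)$ be smooth, equal to $1$ for $|b|\leq\frac1{10}$ and to $0$ for $|b|\geq\frac15$. Both are invariant under $T_*$ and $A_*$, so
\[
\omega f=(1-T_*)\big[\omega\psi\,(1-A_*)f_0\big]+(1-A_*)\big[\omega(1-\psi)\,(1-T_*)f_0\big].
\]
Statement (ii) applies on the support of the first bracket, and (i) on that of the second. Splitting each bracket according to the value of $t$, we write $\omega f$ as a finite sum of functions $G-G\circ\Phi_{-t}$. In each term the flow from $\supp G$ stays in $M$ for time $t$. Each term therefore integrates to zero over every maximal geodesic, and
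\begin{equation}\label{eq:transv}
I_mf=I^wf,\qquad w(v)f=(1-\omega(\dot z))\langle f,v\rangle .
\end{equation}
On the support of this weight, $|\dot z|$ is bounded below.

Take $\chi\in C_c^\infty(B)$ with $\chi(o,0)\neq0$. For (a), let $f_0=\chi\,\mathbf 1_{\{z>0\}}(\D r)^m$. The wavefront set of $f$ consists of multiples of $\D z$, and these annihilate no vector in $\supp w$. By \eqref{eq:transv} and the form of the canonical relation, $I_mf$ is smooth. On the other hand, the contraction of $(\D r)^m$ with $\PD_z$ vanishes, so $\delta f\in L^2$. Elliptic regularity for $\delta d$ gives $f-\sol f\in H^1_{\rm loc}(\Mi)$. Since $f$ has a nonzero jump across $\{z=0\}$, it is not in $H^{1/2}_{\rm loc}$, and neither is $\sol f$.

For (b), let $\tilde f_\lambda$ be given by \eqref{eq:ghost} with $f_0=\chi e^{\I\lambda z}(\D r)^m$. Its $L^2$ norm is independent of $\lambda$, and we normalize it to be $1$. Integration by parts along the geodesics in \eqref{eq:transv} gives $I_m\tilde f_\lambda=O(\lambda^{-\infty})$ with all derivatives. Let $f_\lambda$ be the solenoidal part of $\tilde f_\lambda$. Then $I_mf_\lambda=I_m\tilde f_\lambda$ and $\|f_\lambda\|_{H^k}=O(\lambda^k)$. Finally, $\delta\tilde f_\lambda$ is a sum of fixed smooth fields multiplied by $e^{\pm\I\lambda z}$, so it tends to $0$ in $H^{-1}$. Hence $\|f_\lambda-\tilde f_\lambda\|_{L^2}\to0$, and $\|f_\lambda\|_{L^2}\to1$. \qed

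\begin{thebibliography}{99}

\bibitem{Am} S. Amar, \emph{A simple manifold with no convex foliation in three dimensions and above}, arXiv:2611.39351.

\bibitem{AS} Y. M. Assylbekov and P. Stefanov, \emph{Sharp stability estimate for the geodesic ray transform}, Inverse Problems 36 (2020), 025013.

\bibitem{Be} A. L. Besse, \emph{Manifolds all of whose geodesics are closed}, Springer, 1978.

\bibitem{CL} M. Ceki\'c and T. Lefeuvre, \emph{Generic injectivity of the X-ray transform}, arXiv:2107.05119.

\bibitem{DS} N. S. Dairbekov and V. A. Sharafutdinov, \emph{On conformal Killing symmetric tensor fields on Riemannian manifolds}, Siberian Adv. Math. 21 (2011), 1--41.

\bibitem{FSU} B. Frigyik, P. Stefanov and G. Uhlmann, \emph{The X-ray transform for a generic family of curves and weights}, J. Geom. Anal. 18 (2008), 89--108.

\bibitem{GS} V. Guillemin and S. Sternberg, \emph{Geometric asymptotics}, Amer. Math. Soc., 1977.

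\bibitem{HK} S. Holman and V. P. Krishnan, \emph{Ray transform of symmetric tensor fields on Riemannian manifolds with conjugate points}, arXiv preprint, January 2025.

\bibitem{HU} S. Holman and G. Uhlmann, \emph{On the microlocal analysis of the geodesic X-ray transform with conjugate points}, J. Differential Geom. 108 (2018), 459--494.

\bibitem{Ho} L. H\"ormander, \emph{The analysis of linear partial differential operators IV}, Springer, 1985.

\bibitem{JR} S. R. Jathar and J. Railo, \emph{Double fibration transforms: geometry and microlocal analysis}, arXiv:2611.01760.

\bibitem{KT} W. Klingenberg and F. Takens, \emph{Generic properties of geodesic flows}, Math. Ann. 197 (1972), 323--334.

\bibitem{La} K. Lam, \emph{Simple manifolds need not admit strictly convex foliations}, arXiv:2611.39358.

\bibitem{MST} M. Mazzucchelli, M. Salo and L. Tzou, \emph{A general support theorem for analytic double fibration transforms}, arXiv:2306.05906.

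\bibitem{MSU} F. Monard, P. Stefanov and G. Uhlmann, \emph{The geodesic ray transform on Riemannian surfaces with conjugate points}, Comm. Math. Phys. 337 (2015), 1491--1513.

\bibitem{PSU} G. P. Paternain, M. Salo and G. Uhlmann, \emph{Tensor tomography on surfaces}, Invent. Math. 193 (2013), 229--247.

\bibitem{Sh} V. A. Sharafutdinov, \emph{Integral geometry of tensor fields}, VSP, 1994.

\bibitem{Sm} K. T. Smith, \emph{Formulas to represent functions by their derivatives}, Math. Ann. 188 (1970), 53--77.

\bibitem{SU04} P. Stefanov and G. Uhlmann, \emph{Stability estimates for the X-ray transform of tensor fields and boundary rigidity}, Duke Math. J. 123 (2004), 445--467.

\bibitem{SU05} P. Stefanov and G. Uhlmann, \emph{Boundary rigidity and stability for generic simple metrics}, J. Amer. Math. Soc. 18 (2005), 975--1003.

\bibitem{SU08} P. Stefanov and G. Uhlmann, \emph{Integral geometry of tensor fields on a class of non-simple Riemannian manifolds}, Amer. J. Math. 130 (2008), 239--268.

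\bibitem{SU12} P. Stefanov and G. Uhlmann, \emph{The geodesic X-ray transform with fold caustics}, Anal. PDE 5 (2012), 219--260.

\bibitem{SUV} P. Stefanov, G. Uhlmann and A. Vasy, \emph{Inverting the local geodesic X-ray transform on tensors}, J. Anal. Math. 136 (2018), 151--208.

\bibitem{UV} G. Uhlmann and A. Vasy, \emph{The inverse problem for the local geodesic ray transform}, Invent. Math. 205 (2016), 83--120.

\end{thebibliography}
\end{document}
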